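\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\one}{\mathbf 1}
\newcommand{\kk}{\mathbf k}
\newcommand{\HZ}{\mathrm H\Z}
\newcommand{\HQ}{\mathrm H\Q}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\calO}{\mathcal O}
\newcommand{\ZR}{\mathcal Z}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\et}{\text{\'et}}

\begin{document}

\title{Stable connectivity of smooth projective schemes over a regular base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
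By a theorem of Morel, a smooth variety over a field has no stable motivic homotopy sheaves in negative degrees. Morel conjectured the same over regular bases, and Ayoub disproved this. The known substitute over a base of dimension $d$ is vanishing in degrees below $-d$.

We prove that for smooth projective schemes over a regular excellent base no shift is needed: the sheaves $\underline\pi^{\PP^1}_{i+j,j}(X)$ vanish for all $i<0$, up to $p$-primary torsion at points of residue characteristic $p$. The vanishing is integral if the base is smooth over $\Z[1/2]$ or over a field of characteristic different from $2$. For the complement of a normal crossing divisor we bound the shift by the excess dimension of the fibres of the strata.

Both results follow from a vanishing theorem for the motivic stable cohomotopy of a regular projective scheme over a local ring, in which the dimension of the closed fibre replaces the Krull dimension. Arbitrary ramification is allowed. In place of a presentation lemma, we show that a cohomology class on a regular scheme is, after an alteration, pulled back from a smooth arithmetic scheme.
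\end{abstract}

\subjclass{14F42, 14C25, 55Q10}
\keywords{stable motivic homotopy groups, connectivity theorems, moving lemmas, regular schemes.}
\maketitle

\section{Introduction}

\subsection{The stable connectivity conjecture over a base.}
For a smooth scheme $X$ over $S$, let $\underline\pi^{\PP^1}_{i+j,j}(X)$ be the Nisnevich sheaf on smooth $S$-schemes associated with
\[U\mapsto[\Sigma^{i+j,j}\Sigma^\infty U_+,\Sigma^\infty X_+]_{\SH(S)}.\]

\begin{theorem}[Morel \cite{Mor}]
If $S$ is the spectrum of a field, then $\underline\pi^{\PP^1}_{i+j,j}(X)=0$ for all $i<0$ and all $j$.
\end{theorem}

Morel conjectured that his connectivity theorem extends to regular bases. Ayoub \cite{Ayo} showed that it does not, and attention moved to vanishing for $i<-\dim S$. This was proved by Schmidt and Strunk \cite{SS} over Dedekind schemes and by Deshmukh, Hogadi, Kulkarni and Yadav \cite{DHKY} over noetherian domains, in both cases with infinite residue fields. Druzhinin \cite{Dru} removed the condition on residue fields, and Bouis and Kundu \cite{BK} obtained an unstable and non-noetherian version. Without a shift much less is known, even for $X=S$. R\"ondigs \cite{Ron} recently showed that the sphere spectrum over $\Z$ has no negative stems.

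We show that over a regular base the shift is governed by the behaviour of $X$ at infinity, and disappears if $X$ is projective.

\begin{theorem}\label{th:Conn}
Let $S$ be a regular excellent scheme of finite dimension, and let $X$ be smooth and projective over $S$. Let $U$ be an essentially smooth local henselian $S$-scheme, with closed point lying over $s\in S$, and let $p=\operatorname{char}\kappa(s)$. For $i<0$ and $j\in\Z$, the stalk $\underline\pi^{\PP^1}_{i+j,j}(X)(U)$
\begin{enumerate}
\item vanishes if $p=0$;
\item is $p$-primary torsion if $p>0$;
\item vanishes if $p$ is odd and $\calO_{S,s}/p$ is regular.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:Open}
Let $S,U,s,p$ be as above. Let $\overline X$ be a regular projective $S$-scheme and $D=\bigcup D_\nu$ a strict normal crossing divisor on it. Suppose that $X=\overline X-D$ is smooth of relative dimension $n$ over $S$. Put $D_I=\bigcap_{\nu\in I}D_\nu$, $D_\emptyset=\overline X$, and
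\[e=\max_I\bigl(\dim (D_I)_s-(n-|I|)\bigr).\]
Then $\underline\pi^{\PP^1}_{i+j,j}(X)(U)$ satisfies \textup{(1)} and \textup{(2)} for all $i<-e$.
\end{theorem}

One always has $e\leq\dim S$, and $e\leq0$ if the strata are flat over $S$. We do not settle the $p$-primary torsion in Theorem \ref{th:Conn} when $p=2$ or $\calO_{S,s}$ is ramified, and we make no claim about $S^1$-spectra.

\begin{remark}
Neither regularity nor projectivity can be dropped. The following example is in the spirit of \cite{Ayo}. Let $Z\subset S=\A^3_{\mathbb C}$ be the surface $xyz=x^4+y^4+z^4$. Blowing up the origin resolves the singularity there, with a triangle of lines as exceptional curve. By cdh descent, the henselization of $Z$ at the origin has motivic cohomology $H^{2,0}=\Z$. By (Q4) below, $\HZ$ is built from connective cells. Hence the sphere over $Z$ has a nonzero homotopy sheaf with $i=-2$. By the localization sequence, the smooth $S$-scheme $S-Z$ has one with $i=-3$.
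\end{remark}

\subsection{The vanishing theorem.}
For a motivic spectrum $E$ and a scheme $X$ over its base, put
\[E^i(X)_j=[\one_X,\Sigma^{i+j,j}E_X]_{\SH(X)},\qquad E^i(X)=\bigoplus_{j\in\Z}E^i(X)_j .\]
We call $j$ the weight, and write $E^i_Z(X)$ for the groups with supports. We call $E$ \emph{connective} if it lies in the subcategory generated under colimits and extensions by the spectra $\Sigma^{j,j}\Sigma^\infty Y_+$ with $Y$ smooth. The shifted connectivity theorems rest on the bound
\begin{equation}\label{eq:dim}
E^i(X)=0\quad\text{for $E$ connective, $X$ noetherian and } i>\dim X,
\end{equation}
see \cite[\S3]{SS} and \cite[\S\S3--4]{Dru}. For the sphere spectrum we replace $\dim X$ by the dimension of a fibre.

\begin{theorem}\label{th:Van}
Let $R$ be an excellent henselian local ring of residue characteristic $p$. Let $X$ be a regular projective $R$-scheme whose closed fibre has dimension at most $n$, and let $v$ be a virtual vector bundle of rank $0$ on $X$. For $i>n$, the group $(\Sigma^v\one)^i(X)$ vanishes if $p=0$, is $p$-primary torsion if $p>0$, and vanishes if $p$ is odd and $X\otimes\F_p$ is regular.
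\end{theorem}

Here $R$ may be singular and $X$ need not be flat over $R$. Theorem \ref{th:Conn} follows by Atiyah duality. The proof also gives the corresponding vanishing of the motivic cohomology groups $H^{a,j}(X)$ for $a>j+n$.

For $X=\Spec R$ and rational motivic cohomology, this is Soul\'e's bound on Adams weights \cite{Sou}. The closest recent work is that of Chen and Ding \cite{ChD}. Assuming the resolution of singularities announced in December 2026, they prove integral vanishing of Chow groups and of the groups $\MGL^{2j,j}$, $j>0$, for regular local rings. That is the case $X=\Spec R$, $a=2j$, for oriented theories. We do not use resolution of singularities.

\subsection{The proof over a field.}
Suppose that $X$ is a localization of a smooth variety $Y$. By Morel's theorem, a class of degree $i$ on $Y$ is supported in codimension $i$. If $i>n$, one moves the support off the closed fibre of $X$, and then it misses $X$ by properness. This belongs to the circle of ideas around Chow's moving lemma; see \cite{Lev,Schr} for cohomological versions.

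\subsection{The proof over a regular base.}
A ramified regular scheme need not be smooth over any base of smaller dimension, so no presentation lemma applies to it. Our main step is Theorem \ref{th:Ext}, which concerns cohomology with coefficients in Milnor $K$-theory modulo $\ell$. It says that for each class on $X$ there are an alteration $W\to X$ and a map $W\to Y$, with $Y$ \emph{smooth} over $\Z[1/\ell]$, such that on $W$ the class is pulled back from $Y$. On the Zariski--Riemann space the class is described by finitely many symbols and relations. We construct $Y$ so that the divisors of the entries and the Steinberg relations are reproduced exactly. The multiplicative relations then hold up to units, whose $\ell$-th roots can be extracted without losing smoothness.

Next we move $W$ inside a smooth scheme over $X$ (Theorem \ref{th:Move}). The method is linkage, with an induction on the dimension of a closed fibre. The same induction, for fundamental classes in projective space over a local ring, appears in \cite[Theorem 3.1]{ChD}. We need a version with supports, in an ambient scheme that is not proper. Rational coefficients are treated by $K$-theory. We pass from motivic cohomology to the sphere by the usual analysis of the elements $\eta$ and $\rho$.

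\subsection{Notation and quoted results.}
We freely use the six operations, continuity and cdh descent for $\SH$ \cite{CD}. The elements $\eta$ and $\rho=[-1]$ act on $E^i(X)$ with weights $-1$ and $1$. Over any base they commute and satisfy $\eta(2+\eta\rho)=0$; see \cite[\S2]{Ron}. Fix a prime $\ell$, and put $B=\Spec\Z[1/\ell,\zeta_\ell]$ and $k_*(K)=K^M_*(K)/\ell$. We use the following results.

\begin{itemize}
\item[(Q1)] The motivic cohomology spectrum $\HZ$ is oriented, is stable under pullback, and has no cohomology in negative weights. On $\Z[1/\ell]$-schemes, $\Z/\ell(j)$ is the cdh sheafification of $\tau^{\leq j}R\Gamma_{\et}(-,\mu_\ell^{\otimes j})$, multiplicatively \cite[Theorem 1.1]{BEM}. The Chern character is an equivalence of ring spectra $\mathrm{KGL}_\Q\simeq\bigoplus_j\Sigma^{2j,j}\HQ$ \cite[\S14]{CD}.

\item[(Q2)] Over $B$, let $\kk$ be the cofibre of the map $\tau\colon\Sigma^{0,-1}\HZ/\ell\to\HZ/\ell$ given by $\zeta_\ell$. If $V$ is a henselian valuation ring over $B$, or a local ring of a smooth $B$-scheme, then $\kk^i(V)=0$ for $i\neq0$ and $\kk^0(V)_j=H^j_{\et}(V,\mu_\ell^{\otimes j})$. In the first case this follows from (Q1). In the second it follows from \cite[Theorem 1.2]{Gei}, which also shows that $\kk^0(V)$ injects into $\kk^0(\operatorname{Frac}V)$. For a field, $\kk^0(K)=k_*(K)$ by the norm residue theorem \cite{Voe}.

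\item[(Q3)] (Purity.) Let $x$ be a point of codimension $c$ of a regular scheme $P$, and let $P_x=\Spec\calO_{P,x}$. Then $E^i_x(P_x)_j\cong E^{i-c}(\kappa(x))_{j-c}$ in each of two cases. In the first, $\ell$ is invertible on $P$ and $E$ is an $\ell$-local cellular spectrum, for example $\HZ_{(\ell)}$. This is a theorem of Jin \cite[Theorem 1.4, Corollary 1.5]{Jin}. In the second, $E=\HZ$ and $P$ is essentially smooth over $\Z$ or $\F_\ell$ \cite{Spi}.

\item[(Q4)] Let $M$ be the $\ell$-localization of $\MGL/(a_1,a_2,\dots)$, where the $a_k$ generate the Lazard ring. The map $M\to\HZ_{(\ell)}$ is an equivalence over $\Z[1/\ell]$. Over $\F_\ell$ it is an isomorphism on the zeroth homotopy modules, which are $\ell$-local Milnor $K$-theory \cite{Hoy,Spi}. Moreover, $M$ is obtained from $\one_{(\ell)}/\eta$ by attaching $\ell$-local cells $S^{a,b}$ with $a-b\geq2$, finitely many for each value of $a-b$. This follows from the Schubert cell structure of $\MGL$, since killing $a_k$ adds a copy of the cells shifted by $(2k+1,k)$.

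\item[(Q5)] Let $X$ be integral and projective over a ring essentially of finite type over $\Z[1/\ell]$, and let $Z\subsetneq X$ be closed. There is a projective alteration $W\to X$ of degree prime to $\ell$, with $W$ regular and integral, such that the preimage of $Z$ is a strict normal crossing divisor (Gabber, \cite[Expos\'e X, \S2]{ILO}).

\item[(Q6)] For $X$ noetherian of finite dimension, $\SH(X)[\rho^{-1}]$ is the category of sheaves of spectra on the real spectrum $X_r$ \cite{Bac}. Real spectra satisfy proper base change. The cohomological dimension of $X_r$ is at most $\dim X$, and is zero if $X$ is local \cite[16.2, 7.6, 19.2.1]{Sch}.

\item[(Q7)] Over a field of characteristic different from $2$ and of finite virtual $2$-cohomological dimension, the map $\one^\wedge_2\to\one^\wedge_{2,\eta}$ is an isomorphism on bigraded homotopy groups \cite[Theorem 5.1]{BH}.
\end{itemize}

In Sections 2--4, $R$ is a local ring essentially of finite type over $\Z$, and $X$ is a regular projective $R$-scheme. A subscript $0$ denotes the closed fibre over $R$. We assume one of the following:
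\begin{itemize}
\item[(a)] $\ell$ is invertible in $R$;
\item[(b)] $\ell$ is the residue characteristic of $R$, and $X\otimes\F_\ell$ is regular.
\end{itemize}
In case (b), each component of $X$ is essentially smooth over $\Z_{(\ell)}$ or $\F_\ell$.

\section{Moving theorem}

Let $P$ be smooth and quasi-projective of relative dimension $N$ over $X$. Let $Z\subset P$ be closed of codimension at least $N$. By (Q3) and the coniveau spectral sequence, $H^{2N,N}_Z(P,\Z_{(\ell)})$ is the group of $\Z_{(\ell)}$-cycles of codimension $N$ supported on $Z$. As usual, this identification respects projective pushforward. It sends the Euler class of a regular section of a bundle of rank $N$ to the cycle of its zero scheme.

Let $E$ be an $\HZ_{(\ell)}$-module over $X$. Let $Z,T\subset P$ be any closed subsets with $Z\cap T$ proper over $X$. For $\xi\in H^{2N,N}_Z(P,\Z_{(\ell)})$ and $\beta\in E^i_T(P)$, put
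\[\langle\xi,\beta\rangle=\tr(\xi\cup\beta)\in E^i(X),\]
where $\tr\colon E^{i+N}_{Z\cap T}(P)\to E^i(X)$ is the trace of the smooth map $P\to X$. The pairing commutes with base change in $X$ and satisfies the projection formula for $P\times\PP^m\to P$. We keep the same letters for subsets and classes pulled back along such projections.

\begin{theorem}\label{th:Move}
Assume that $R$ has infinite residue field. Let $P$ be open in a projective $X$-scheme $\overline P$. Let $T'\subset T\subset\overline P$ be closed subsets with
\[T-P\subset T',\qquad\dim T_0\leq N,\qquad\dim T'_0<N .\]
Let $\beta\in E^i_{T\cap P}(P)$, and let $W\subset P$ be regularly immersed of codimension $N$ and proper over $X$. Then $\langle[W],\beta\rangle$ is a sum of terms $\pm\langle[W'],\beta\rangle$, where $W'\subset P\times\PP^m$ is closed and regularly immersed of codimension $N+m$, and $W'\cap T$ is finite over $R$ and disjoint from $T'$.

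In particular, $\langle[W],\beta\rangle=0$ if $T=T'$.
\end{theorem}

\begin{proof}
Call a subscheme $W'$ as in the statement \emph{good}. The hypotheses survive replacing $P$ by $P\times\PP^m$, so we may assume $N\geq1$. Put $\partial=T-P$. We prove the assertion for every regularly immersed closed $W\subset P$ of codimension $N$ whose schematic closure $\overline W\subset\overline P$ misses $\partial$. For such $W$ the set $W\cap T$ is proper over $R$. We use induction on $e=\dim(W\cap T)_0$. If this fibre is empty, then so is $W\cap T$, and the pairing is zero.

Let $\pi\colon\widetilde P\to P$ be the blow-up of $W$, with exceptional divisor $\mathbb E$. Then $\mathbb E$ is a $\PP^{N-1}$-bundle over $W$, and $\widetilde P$ is regularly immersed of codimension $m$ in some $P\times\PP^m$. Choose $k$ such that the twisted ideal sheaves $I_{\overline W}(k)$ and $I_\partial(k)$ on $\overline P$ are globally generated. A section $h$ of $I_{\overline W}(k)$ gives a section $\tilde h$ of $\calO(k)(-\mathbb E)$ on $\widetilde P$, and these sections generate that line bundle.

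By Lemma \ref{lm:gen} we can choose sections $h_1,\dots,h_N$ of $I_{\overline W}(k)$ successively so that the $\tilde h_\nu$ cut each of
\[\widetilde P,\qquad\mathbb E,\qquad(\mathbb E\cap\pi^{-1}T)_0\]
properly, and the $h_\nu$ cut $(T-\overline W)_0$ and $(T'-\overline W)_0$ properly. Here ``properly'' means that each section is nonzero at the generic points of the zero locus of the previous ones. Since $\dim T'_0<N$, the zero scheme $V(h)\subset\overline P$ misses $(T'-\overline W)_0$. By properness over $R$ it misses $\partial$.

Put $W_1=V(\tilde h)\subset\widetilde P$. As $\widetilde P$ is Cohen--Macaulay, $W_1$ is regularly immersed of codimension $N+m$ in $P\times\PP^m$. Its closure lies over $V(h)$, so it misses $\partial$. The set $W_1\cap\mathbb E$ has codimension $N$ in $\mathbb E$. Hence it contains no generic point of $W_1$, and no point lying over a generic point of $W$. The latter means that the $h_\nu$ generate the ideal of $W$ at its generic points. Therefore $V(h)\cap P$ has codimension $N$, and
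\begin{equation}\label{eq:link}
[V(h)\cap P]=[W]+\pi_*[W_1].
\end{equation}

The part of $(W_1\cap T)_0$ inside $\mathbb E$ has dimension at most $(e+N-1)-N=e-1$. The part outside $\mathbb E$ is finite and misses $T'$. So $W_1$ is good if $e=0$, and the induction hypothesis applies to it if $e>0$.

It remains to treat the left side of \eqref{eq:link}. By Lemma \ref{lm:gen}, choose sections $g_\nu$ of $I_\partial(k)$ such that the $h_\nu+g_\nu$ cut $P$, $(T-\partial)_0$ and $(T'-\partial)_0$ properly. The zero scheme of $h+tg$ on $\overline P\times\A^1$ misses $\partial\times\A^1$. Thus its intersection with $T\times\A^1$ lies in $P\times\A^1$ and is proper over $X\times\A^1$. In particular, $W'=V(h+g)\cap P$ is good. Pairing the Euler class of $h+tg$ with $\beta$ gives an element of $E^i(X\times\A^1)$. Its restrictions to $t=0$ and $t=1$ are equal, so $\langle[V(h)\cap P],\beta\rangle=\langle[W'],\beta\rangle$.
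\end{proof}

\begin{lemma}\label{lm:gen}
Let $R$ have infinite residue field. Let $h,g_1,\dots,g_r$ be sections of a line bundle on an $R$-scheme, and let $x_1,\dots,x_s$ be points at each of which some $g_\alpha$ is nonzero. Then some section $h+\sum c_\alpha g_\alpha$ with $c_\alpha\in R$ is nonzero at all these points.
\end{lemma}

\begin{proof}
Take a finite set $C\subset R$ of more than $s$ elements with distinct residues. Differences of its elements are units, so $C$ injects into each $\kappa(x_\nu)$. Hence each point excludes at most $|C|^{r-1}$ elements of $C^r$.
\end{proof}

\section{Extension theorem}

\begin{theorem}\label{th:Ext}
Suppose that we are in case \textup{(a)} and that $X$ is an integral $B$-scheme. Let $\alpha\in\kk^i(X)_j$ with $i\geq0$. Then there exist
\begin{enumerate}
\item a projective $B$-scheme $\overline Y$ with an open subscheme $Y$, smooth of relative dimension $m$ over $B$;
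\item closed subsets $T'\subset T\subset\overline Y$ with $T-Y\subset T'$, such that the fibres of $T$ over $B$ have dimension $\leq m-i$, and those of $T'$ have dimension $<m-i$;
\item a class $\beta\in\kk^i_{T\cap Y}(Y)_j$ whose restriction to $Y-T'$ lifts to $\one^i_{T-T'}(Y-T')$;
\item a projective alteration $f\colon W\to X$ of degree prime to $\ell$, with $W$ regular and integral, and a $B$-morphism $g\colon W\to Y$,
\end{enumerate}
such that $f^*\alpha=g^*\beta$ in $\kk^i(W)$.
\end{theorem}

\begin{proof}
\emph{Step 1: a finite description of $\alpha$.}
Let $K$ be the function field of $X$. Let $\ZR=\varprojlim X'$ be the limit of the blow-ups of $X$ in nonzero ideals; its points are the valuation rings of $K$ with a centre on $X$. The weight $j$ part of $\kk$ defines a Zariski sheaf of spectra on each $X'$, and these are uniformly bounded above by (Q1). By continuity, the colimit of their pullbacks to $\ZR$ has stalk cohomology $\kk^*(V)_j$ at $V$. By Lemma \ref{lm:val} below, this colimit is the subsheaf $\mathcal U$ of the constant sheaf $k_j(K)$ generated by symbols of units. Hence
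\begin{equation}\label{eq:ZR}
\varinjlim\kk^i(X')_j=H^i(\ZR,\mathcal U).
\end{equation}

Give $\{*,0,1,\infty\}$ the topology in which $0,1,\infty$ are closed points and $*$ is generic. For a finite set $A\subset K-\{0,1\}$, map $\ZR$ to $\{*,0,1,\infty\}^A$ by recording whether the residue of each $a\in A$ is $0$, $1$, $\infty$ or none of these. Let $\Theta_A$ be the image. The sets $\{V: a\in V\}$ generate the topology of $\ZR$, and $\ZR$ is compact in the constructible topology. It follows that $\ZR=\varprojlim\Theta_A$.

Let $\mathcal G_A$ be the subsheaf of the constant sheaf $k_j(K)$ on $\Theta_A$ generated by the symbols with entries in $A$, each taken over the open set where its entries are units. The colimit of the pullbacks of the $\mathcal G_A$ is $\mathcal U$. Cohomology commutes with cofiltered limits of spectral spaces, so the image of $\alpha$ in \eqref{eq:ZR} comes from a class
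\[\gamma\in H^i(\Theta_A,\mathcal G_A)\]
for some $A$, which we fix.

Next we record the relations among these symbols. The kernel of $(\F_\ell^A)^{\otimes j}\to k_j(K)$ is finite. Each of its elements becomes, in $(K^\times/\ell)^{\otimes j}$, a combination of tensors containing two adjacent entries $a$ and $1-a$. Choose such expressions, and a finite set $A_1$ with $A\subset A_1\subset K-\{0,1\}$ that contains all their entries. Let $\Lambda$ be the free abelian group on symbols $e_a,e'_a$ for $a\in A_1$. Define $\varphi\colon\Lambda\to K^\times$ by $e_a\mapsto a$ and $e'_a\mapsto1-a$. Choose finitely many generators $\lambda$ of $\varphi^{-1}(K^{\times\ell})$, and write $\varphi(\lambda)=w_\lambda^\ell$. Let $A_2$ consist of $A_1$ and the $w_\lambda$ different from $1$.

\emph{Step 2: the alteration.}
Apply (Q5) to the closure of the graph of $X\dashrightarrow(\PP^1)^{A_2}$. We obtain $f\colon W\to X$ and a strict normal crossing divisor $D_1\cup\dots\cup D_r$ on $W$ such that each $a\in A_2$ is a morphism $W\to\PP^1$ with
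\[a^*(c)=\sum_\nu n_{a,c,\nu}D_\nu\qquad(c=0,1,\infty).\]
Let $\Theta$ be the set of $I\subset\{1,\dots,r\}$ with $D_I\neq\emptyset$. It is closed under passing to subsets, and we declare open those of its subsets that have the same property. For each $I\in\Theta$ some point of $W$ lies on exactly the $D_\nu$ with $\nu\in I$, and this point is the centre of a valuation. The image of that valuation in $\Theta_A$ is determined by $I$ and the numbers $n_{a,c,\nu}$. This defines a continuous map $\Theta\to\Theta_A$. Denote the pullbacks of $\mathcal G_A$ and $\gamma$ by $\mathcal G$ and $\gamma$.

\emph{Step 3: the scheme $Y$.}
Write each $\calO(D_\nu)$ as a quotient of two globally generated line bundles. This gives a map from $W$ to a product $\Pi$ of projective spaces over $B$, and line bundles $L_\nu$ on $\Pi$ that pull back to $\calO(D_\nu)$. Let $Q$ be the product over $\Pi$ of the projective completions of the $L_\nu$, and let $\Delta_\nu\subset Q$ be the divisors given by the zero sections. The canonical sections of the $\calO(D_\nu)$ define a map $W\to Q$ under which $\Delta_\nu$ pulls back to $D_\nu$. It lands in the open set $Q^{\Theta}$ of points $q$ with $\{\nu: q\in\Delta_\nu\}\in\Theta$.

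Put $\Delta_{a,c}=\sum_\nu n_{a,c,\nu}\Delta_\nu$. For fixed $a$, the three divisors $\Delta_{a,c}$ are pairwise disjoint on $Q^\Theta$. Let $Q'\to Q$ be the blow-up of the product, over $a\in A_2$, of the ideals $\sum_c\calO(-\Delta_{a,c})$. It is an isomorphism over $Q^\Theta$. On $Q'$, the kernel
\[\mathcal V_a=\ker\Bigl(\bigoplus_c\calO(-\Delta_{a,c})\to\calO\Bigr)\]
is a subbundle of rank $2$. Let $\overline Y{}^\flat$ be the product over $Q'$ of the $\PP^1$-bundles of lines in the $\mathcal V_a$. Let $Y^\flat\subset\overline Y{}^\flat$ be the open set over $Q^\Theta$ on which each tautological line projects isomorphically to all three summands. Then $Y^\flat$ is smooth over $Q^\Theta$. It is dense in every fibre over $Q^\Theta$, because at each point at most one of the three maps $\calO(-\Delta_{a,c})\to\calO$ vanishes.

The three resulting maps $z_{a,c}$ from the tautological line to $\calO$ have sum zero, and their divisors on $Y^\flat$ are the $\Delta_{a,c}$. So the function $\tilde a=-z_{a,0}/z_{a,\infty}$ satisfies
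\begin{equation}\label{eq:div}
\operatorname{div}(\tilde a)=\Delta_{a,0}-\Delta_{a,\infty},\qquad\operatorname{div}(1-\tilde a)=\Delta_{a,1}-\Delta_{a,\infty}.
\end{equation}
The line subbundles
\[(-a,\ a-1,\ 1)\colon\calO_W(-a^*\infty)\to\bigoplus_c\calO_W(-a^*c)\]
lift $W\to Q^\Theta$ to a map $W\to Y^\flat$, under which $\tilde a$ pulls back to $a$.

Define $\tilde\varphi$ on $\Lambda$ by $e_a\mapsto\tilde a$ and $e'_a\mapsto1-\tilde a$, and put $\tilde1=1$. The function $\varepsilon_\lambda=\tilde\varphi(\lambda)/\tilde w_\lambda^{\,\ell}$ pulls back to $1$ on $W$. By \eqref{eq:div}, its divisor is a combination of the $\Delta_\nu$, whose coefficients are the orders of its pullback along the $D_\nu$. Hence $\varepsilon_\lambda$ is a unit on $Y^\flat$.

Let $Y\to Y^\flat$ be the finite \'etale cover obtained by adjoining $\ell$-th roots of all the $\varepsilon_\lambda$. Choosing the root $1$ gives $g\colon W\to Y$. Let $\overline Y$ be the normalization of $\overline Y{}^\flat$ in $Y$. It is finite over $\overline Y{}^\flat$, and $Y$ is the preimage of $Y^\flat$ in it. This gives (1).

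\emph{Step 4: the class $\beta$.}
Let $K'$ be the function field of a component of $Y$. By construction, $\tilde\varphi\colon\Lambda\to K'^\times/\ell$ factors through the image $\overline\Lambda$ of $\Lambda$ in $K^\times/\ell$. The map $\overline\Lambda^{\otimes j}\to(K^\times/\ell)^{\otimes j}$ is injective, so the expressions chosen in Step 1 are identities in $\overline\Lambda^{\otimes j}$. Thus every relation in $k_j(K)$ among the symbols $\{a_1,\dots,a_j\}$ with $a_\nu\in A$ also holds among the symbols $\{\tilde a_1,\dots,\tilde a_j\}$ in $k_j(K')$.

By (Q2), on the Zariski site of $Y$ the weight $j$ part of $\kk$ is a sheaf of abelian groups $\mathcal H$, whose sections are determined by their generic values. Let $\theta\colon Y\to\Theta$ send $y$ to $\{\nu: y\in\Delta_\nu\}$. By \eqref{eq:div} and the previous paragraph, the rule $a\mapsto\tilde a$ defines a map of sheaves $\theta^{-1}\mathcal G\to\mathcal H$.

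The open set $\{|I|<i\}\subset\Theta$ has Krull dimension less than $i$. So $\gamma$ lifts to a class with supports in $\{|I|\geq i\}$. Let $\beta$ be the image of such a lift in
\[H^i_{Y^{(i)}}(Y,\mathcal H)=\kk^i_{Y^{(i)}}(Y)_j,\qquad Y^{(i)}=\theta^{-1}\{|I|\geq i\}.\]
On the Zariski--Riemann space of $W$, both $f^*\alpha$ and $g^*\beta$ are the pullback of $\gamma$. By \eqref{eq:ZR} for $W$, they agree on a blow-up of $W$. Replace $W$ by an alteration of this blow-up as in (Q5). This gives (4) and the equality $f^*\alpha=g^*\beta$.

\emph{Step 5: properties \textup{(2)} and \textup{(3)}.}
Let $T\subset\overline Y$ be the preimage of the closure in $Q'$ of $Q^\Theta\cap\bigcup_{|I|=i}\Delta_I$. Then $T\cap Y=Y^{(i)}$. Put $T'=T-(Y^{(i)}-Y^{(i+1)})$.

Locally over $\Pi$, the scheme $Q'$ is the blow-up of $(\PP^1)^r_\Pi$ in a monomial ideal. The closure of $Q^\Theta\cap\Delta_I$ is the closure of a torus orbit of codimension $|I|$, and is covered by spectra of monoid algebras. So the orbit is dense in each fibre of this closure over $B$. Over the orbit, $Y^\flat$ is fibrewise dense in $\overline Y{}^\flat$. Since $\overline Y\to\overline Y{}^\flat$ is finite, (2) follows.

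In the open set $\{|I|\leq i\}\subset\Theta$, the support of our class consists of the closed points $I$ with $|I|=i$. The local cohomology of $\mathcal G$ at such a point is computed by the complex of stalks
\[\mathcal G_I\to\bigoplus_{\nu\in I}\mathcal G_{I-\{\nu\}}\to\dots\to\mathcal G_\emptyset\]
in degrees $0,\dots,i$. So every class of degree $i$ is the iterated boundary of an element of $\mathcal G_\emptyset$, that is, of a sum of symbols. Therefore, on $Y-T'=Y-Y^{(i+1)}$, the class $\beta$ is a sum of iterated boundaries of symbols of units on $Y-\bigcup\Delta_\nu$. Symbols of units lift to the sphere spectrum, and boundary maps are natural in the spectrum. This proves (3).
\end{proof}

\begin{lemma}\label{lm:val}
Let $V$ be a valuation ring of finite rank over $B$, with fraction field $K$. Then $\kk^i(V)=0$ for $i\neq0$, and $\kk^0(V)$ maps isomorphically onto the subring $U(V)\subset k_*(K)$ generated by $V^\times$.
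\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal and $\kappa$ the residue field. For $0\neq x\in\mathfrak m$ and $y\in x\mathfrak m$, put $w=1-(1-x)y/x$. Then $1-xw=(1-x)(1+y)$, and the Steinberg relations for $x$ and $xw$ give
\begin{equation}\label{eq:St}
\{1+y,x\}=\{w,(1-x)(1+y)\}.
\end{equation}

Rank zero is (Q2). Suppose that $V$ has rank one. Let $V^h$ be its henselization and $K^h$ the fraction field of $V^h$. Let $J\subset k_*(K)$ be the ideal generated by $1+\mathfrak m$. The ring $k_*(K)/J$ is a free $k_*(\kappa)$-module on the products of distinct members of a lifted basis of the value group modulo $\ell$ \cite[Chapter 26]{Efr}. The same applies to $K^h$, whose principal units are $\ell$-divisible. So $k_*(K^h)=k_*(K)/J$, and this ring contains $\kk^0(V^h)=k_*(\kappa)$. The Nisnevich Mayer--Vietoris sequence for $V,K,V^h,K^h$ now shows that $\kk^i(V)=0$ for $i\neq0$, and that $\kk^0(V)=U(V)+J$.

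Consider $\{1+y,x\}$ with $0\neq y\in\mathfrak m$ and $x\in K^\times$. Multiplying $x$ by a power of $-y$ does not change this symbol. As the rank is one, we can thus arrange that $x$ is a unit or that \eqref{eq:St} applies. By iteration, $J=\{1+\mathfrak m\}\cdot U(V)\subset U(V)$.

In higher rank, let $\mathfrak p$ be the prime of height one. Motivic spectra satisfy Milnor excision \cite{EHIK}, which we apply to $V=V_{\mathfrak p}\times_{\kappa(\mathfrak p)}V/\mathfrak p$. By the above, $\kk^0(V_{\mathfrak p})\to k_*(\kappa(\mathfrak p))$ is onto, with kernel $J=\{1+\mathfrak p\}\cdot U(V_{\mathfrak p})$. By induction on the rank, $\kk^i(V)=0$ for $i\neq0$, and $\kk^0(V)=U(V)+J$. If $y\in\mathfrak p$ and $x\in\mathfrak m-\mathfrak p$, then $w\in1+\mathfrak p$ in \eqref{eq:St}. Iterating again gives $J\subset U(V)$.
\end{proof}

\section{Vanishing theorem}

\begin{theorem}\label{th:VanFT}
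Let $\dim X_0\leq n$, let $v$ be a virtual bundle of rank $0$ on $X$, and put $F=\Sigma^v\one_{(\ell)}$. In case \textup{(b)} assume that $\ell$ is odd. Then $F^i(X)=0$ for $i>n$.
\end{theorem}

\begin{proof}
\emph{Step 1: we may assume that the residue field is infinite.}
Let $R(t)$ be the localization of $R[t]$ at the ideal generated by the maximal ideal of $R$. Suppose that $\alpha\in F^i(X)$ vanishes over $R(t)$. Then it vanishes over $R[t][1/g]$, for some $g$ with nonzero reduction. For every large $k$ there is a monic $u\in R[t]$ of degree $k$ whose reduction is prime to that of $g$, and then $V(u)\cap V(g)=\emptyset$. Multiply $\alpha$ by the Euler class of $u$, with supports in $V(u)$, and take the trace along $\A^1$. This gives $k_\epsilon\alpha=0$, where $k_\epsilon=\sum_{0\leq a<k}\langle(-1)^a\rangle$ \cite[Appendix B]{EHKSY}. Since $(k+1)_\epsilon-k_\epsilon$ is a unit, $\alpha=0$. So we may replace $R$ by $R(t)$.

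\emph{Step 2: in case \textup{(a)}, $(\HZ/\ell)^i(X)=0$ for $i>n$, and $F^n(X)\to(\HZ/\ell)^n(X)$ is onto.}
The map is given by the unit and the Thom isomorphism. Using transfers for the \'etale cover of degree $\ell-1$ that adjoins $\zeta_\ell$, we may assume that $X$ is an integral $B$-scheme. There are exact sequences
\[(\HZ/\ell)^{i+1}(X)_{j-1}\to(\HZ/\ell)^i(X)_j\to\kk^i(X)_j .\]
By induction on $j$, it is enough to prove both statements for $\kk$.

Let $\alpha\in\kk^i(X)_j$ with $i\geq n$, and apply Theorem \ref{th:Ext}. Using $g$, embed $W$ as a closed subscheme of $P=Y\times_B\PP^k_X$. Both schemes are regular, so this is a regular immersion, of codimension $N=m+k$. Since $\beta$ and $\alpha$ agree on $W$,
\[\langle[W],\beta\rangle=\deg(f)\,\alpha .\]
The preimages of $T$ and $T'$ in $\overline P=\overline Y\times_B\PP^k_X$ have closed fibres of dimension $\leq N-i+n$ and $<N-i+n$, respectively. If $i>n$, Theorem \ref{th:Move} for the pair $(T,T)$ gives $\alpha=0$.

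If $i=n$, apply it to the pair $(T,T')$. We must lift each term $\langle[W'],\beta\rangle$ to $F^n(X)$. Rename the ambient scheme of $W'$ as $P$, and its relative dimension as $N$. The set $Z=W'\cap T$ is finite over $R$, hence semi-local. So it has an open neighbourhood $P'\subset P-T'$ on which $W'$ is cut out by $N$ functions, and on which $v$ and the tangent bundle $\mathcal T_{P/X}$ are trivial. The functions have an Euler class in $\one^N_{W'}(P')$, and $\beta$ lifts to $\one^n_T(P')$. Using the trivializations, regard the product of these two classes as a class with supports in $Z$ and coefficients in $\Sigma^{\mathcal T_{P/X}+v}\one$. Its trace lies in $F^n(X)$. It maps to $\langle[W'],\beta\rangle$, because the Thom classes of $\HZ$ are invariant under isomorphisms of bundles.

\emph{Step 3: in case \textup{(a)}, $M^i(X)=0$ for $i>n$.}
Here $M=\HZ_{(\ell)}$. The group $M^i(X)$ is torsion by Lemma \ref{lm:Q} below. Its $\ell$-torsion is the cokernel of $M^{i-1}(X)\to(\HZ/\ell)^{i-1}(X)$, which vanishes by Step 2.

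\emph{Step 4: in case \textup{(b)}, $M^i(X)=0$ for $i>n$.}
We may assume that $X$ is connected. It is then an intersection of open subsets of a smooth quasi-projective scheme $Y$, of relative dimension $m$ over $\F_\ell$ or $\Z_{(\ell)}$. Let $\overline Y$ be a projective closure, and let $E$ be an $\HZ_{(\ell)}$-module over the same base. After shrinking $Y$, a given $\alpha\in E^i(X)$ extends to $\beta\in E^i(Y)$. Suppose that $\beta$ is supported on a set whose closure in $\overline Y$ has fibre of dimension at most $m-i$ over $\F_\ell$. Apply Theorem \ref{th:Move} with $P=Y\times X$, with $W$ the graph of $X\to Y$, and with $T=T'$ the preimage of that closure. It gives $\alpha=0$.

Over $\F_\ell$, the condition on supports holds for every connective $E$, by Morel's theorem and the coniveau spectral sequence. The homotopy modules of an $\ell$-local $\MGL$-module are killed by $\eta$. They are therefore modules over Milnor $K$-theory, and so over $\HZ_{(\ell)}$. Using the Postnikov tower and \eqref{eq:dim}, we conclude that over $\F_\ell$
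\begin{equation}\label{eq:Fl}
E^i(X)=0\quad\text{for $i>n$ and every connective $\ell$-local $\MGL$-module $E$.}
\end{equation}
This includes $E=M$.

Over $\Z_{(\ell)}$, first take $E=\HZ_{(\ell)}$. By (Q3), $\beta$ is supported in codimension $i\geq1$. Its leading term lies in the sum of the groups $K^M_*(\kappa(y))_{(\ell)}$ over the points $y$ of codimension $i$, and we may alter it by residues from codimension $i-1$. Suppose that such a point $y$ has characteristic $\ell$. Choose regular parameters $\ell,x_2,\dots,x_i$ at $y$, and let $y'$ be the point defined by $x_2,\dots,x_i$. Its closure is flat over $\Z_{(\ell)}$ and regular at $y$. Only finitely many valuations of $\kappa(y')$ are centred at generic points of the special fibre of this closure. By weak approximation, any symbol at $y$ is the residue of a symbol over $\kappa(y')$ whose entries are units at all the other ones.

So we can make the leading term zero at all points of characteristic $\ell$. Then $\beta$ is supported on a union of flat subschemes of codimension $i$ and subsets of codimension greater than $i$. This satisfies the condition on supports, so $\HZ_{(\ell)}^i(X)=0$.

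By (Q4), the cofibre $C$ of $M\to\HZ_{(\ell)}$ over $\Z_{(\ell)}$ is the pushforward of a $1$-connective $\MGL$-module over $\F_\ell$. By \eqref{eq:Fl} for $X\otimes\F_\ell$, we have $C^{i-1}(X)=0$. Hence $M^i(X)=0$.

\emph{Step 5: the sphere.}
Write $F^i$ for $F^i(X)$, and let $i>n$. All fibres of $X\to\Spec R$ have dimension at most $n$. By (Q6), $X_r$ therefore has cohomological dimension at most $n$. The sheaf on $X_r$ defined by $F$ is locally the constant sheaf of $\ell$-local sphere spectra, so it is connective. Hence $F^i[\rho^{-1}]=0$, and it suffices to show that $\rho$ is injective on $F^i$.

We have $F\wedge M\simeq M$ by the Thom isomorphism. Steps 3 and 4 and Lemma \ref{lm:Nak} below give $(F/\eta)^i=0$. So $\eta$ is surjective on $F^i$, and therefore
\begin{equation}\label{eq:h}
\eta\rho=-2\quad\text{on }F^i.
\end{equation}
If $\ell$ is odd, this finishes the proof.

Let $\ell=2$, so that we are in case (a). The kernel of $\eta$ on $F^i$ is the cokernel of $F^{i-1}\to(F/\eta)^{i-1}$. This is zero for $i>n+1$. For $i=n+1$ it is killed by $\eta$, and hence by $2$, in view of \eqref{eq:h}. By Lemma \ref{lm:Nak} it is then the cokernel of $F^n\to\HZ^n(X)/2$. This is zero by Step 2, since $\HZ^n(X)/2$ embeds in $(\HZ/2)^n(X)$.

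Thus $\eta$ is bijective on $F^i$, and the kernel of $\rho$ on $F^i$ is the same in every weight. This kernel is killed by $2$, so it is a quotient of $(F/\rho)^{i-1}/2\subset(F/(2,\rho))^{i-1}$. By Lemma \ref{lm:weight} it vanishes in large weights. So it is zero.
\end{proof}

\begin{lemma}\label{lm:Q}
If $R$ has infinite residue field and $\dim X_0\leq n$, then $\HQ^i(X)=0$ for $i>n$.
\end{lemma}

\begin{proof}
First let $Z$ be any projective $R$-scheme with $\dim Z_0<j$. We claim that $\mathrm{ch}_j\colon K_0(Z)\to H^{2j,j}(Z,\Q)$ is zero. As $[\calO(1)]-1$ is nilpotent, $K_0(Z)$ is spanned by globally generated bundles. Such a bundle is classified by a map $\psi$ from $Z$ to a Grassmannian $G$ over $\Z$. Let $\Omega\subset G$ be the union of the Schubert varieties of codimension $j$. The complement $G-\Omega$ is paved by affine spaces over $\Z$ of codimension $c<j$, and $H^{2(j-c),j-c}(\Spec\Z,\Q)=0$. So $H^{2j,j}(G-\Omega,\Q)=0$. By Kleiman's dimension count, a general translate of $\psi(Z_0)$ misses $\Omega$. Lift the translating matrix to $R$. By properness, the translated map sends all of $Z$ to $G-\Omega$. It classifies the same bundle, which proves the claim.

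Now let $x\in H^{i+j,j}(X,\Q)$ with $i>n$, and put $m=j-i$. Since $X$ is regular, (Q1) identifies $x$ with an element of $K_m(X)_\Q$. So we may assume $m\geq0$. Let $C$ be the nodal cubic over $\Z$ obtained by gluing $0$ and $\infty$ in $\PP^1$. Cdh descent for the normalization of $C$ gives a class $\sigma\in[\one_C,\Sigma^{1,0}\one_C]$, and shows that external product with $\sigma$ is split injective in every motivic theory. Excision holds for $K$-theory in nonpositive degrees, so the image of $\sigma$ in $KH_{-1}(C)$ lifts to an element $\nu\in K_{-1}(C)$.

The external product $x\,\nu^m\in K_0(X\times C^m)_\Q$ has Chern character $x\sigma^m\in H^{2j,j}(X\times C^m,\Q)$. The closed fibre of $X\times C^m$ has dimension at most $n+m<j$. By the claim, $x\sigma^m=0$, and hence $x=0$.
\end{proof}

\begin{lemma}\label{lm:Nak}
Consider a family of noetherian schemes of bounded dimension, each with a connective $\ell$-local spectrum $F$, and write $F^i$ for the direct sum of their cohomology groups. Let $\mathcal S$ be a Serre class of graded groups that is stable under shifting weights. If $(F\wedge M)^i\in\mathcal S$ for all $i>n$, then $(F/\eta)^i\in\mathcal S$ for all $i>n$. If $\mathcal S=0$, then moreover $(F/\eta)^n/\eta\cong(F\wedge M)^n$, compatibly with the maps from $F^n$.
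\end{lemma}

\begin{proof}
Put $G=F/\eta$. Then $\eta^2G^i=0$. Since $\eta$ is zero on $M$, the group $(G\wedge M)^i$ is an extension of $(F\wedge M)^{i+1}$, with shifted weights, by $(F\wedge M)^i$.

We use descending induction on $i$, which starts by \eqref{eq:dim}. Suppose that $G^{i'}\in\mathcal S$ for all $i'>i$. A cell $S^{a,b}$ with $a-b\geq2$ contributes to the cohomology of $G\wedge M$ in degrees $i-1$ and $i$ only through such groups. By (Q4) and \eqref{eq:dim}, only finitely many cells contribute. So $G^i/\eta\to(G\wedge M)^i$ is an isomorphism modulo $\mathcal S$. For $i>n$ this gives $G^i/\eta\in\mathcal S$, and hence $G^i\in\mathcal S$. For $i=n$ it gives the last assertion.
\end{proof}

\begin{lemma}\label{lm:weight}
Suppose that $2$ is invertible on $X$, and put $G=\one/(2,\rho)$. For each $i$, the group $(\Sigma^vG)^i(X)_j$ vanishes for $j\gg0$.
\end{lemma}

\begin{proof}
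By (Q3) and the coniveau spectral sequence, it suffices to prove that for each $i$ the groups $G^i(\kappa)_j$ vanish for $j\gg0$, uniformly in the residue fields $\kappa$ of $X$. These fields are finitely generated of bounded transcendence degree, so $\operatorname{cd}_2\kappa(\sqrt{-1})\leq c$ for some $c$. Then multiplication by $\rho$ on $H^a_{\et}(\kappa,\Z/2)$ is bijective for $a>c$. By (Q1), uniform vanishing holds for $G\wedge\HZ$.

Apply Lemma \ref{lm:Nak} to the family of all these fields, with $\mathcal S$ the class of graded groups that vanish in large weights. It gives uniform vanishing for $G/\eta$. The spectrum $G/\eta^k$ is filtered by the $\Sigma^{a,a}G/\eta$ with $0\leq a<k$, so the same bounds hold for it, independently of $k$. By (Q7) and the Milnor exact sequence, uniform vanishing holds for $G$.
\end{proof}

\section{Connectivity theorem}

\begin{proof}[Proof of Theorem \ref{th:Van}]
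By Popescu's theorem, the completion $\widehat R$ is a filtered colimit of smooth $R$-algebras. Each of them has a section, because $R$ is henselian. So by continuity, base change to $\widehat R$ is injective on $(\Sigma^v\one)^i(X)$. It also preserves the regularity of $X$ and of $X\otimes\F_p$. We may therefore assume that $R$ is complete.

Write $R$ as a quotient of a power series ring $A$ over a field or a Cohen ring, and embed $X$ in $\PP^k_A$. By Popescu's theorem again, $A$ is a filtered colimit, along local maps, of local rings $A_\lambda$ essentially smooth over $\Q$, $\F_p$ or $\Z_{(p)}$. For large $\lambda$, the pair $(X,v)$ descends to a closed subscheme $X_\lambda\subset\PP^k_{A_\lambda}$ with a virtual bundle. The closed fibre of $X$ is obtained from that of $X_\lambda$ by a field extension.

We claim that $X_\lambda$ is regular for large $\lambda$. Cover the closed fibre of $X$ by finitely many affine open subsets of $\PP^k_A$, on each of which $X$ is defined by as many equations as its codimension. This presentation descends for large $\lambda$. At a point $x$ of the closed fibre, the equations are linearly independent in $\mathfrak m_x/\mathfrak m_x^2$. Hence they are also independent at the image of $x$ in the regular scheme $\PP^k_{A_\lambda}$. So $X_\lambda$ is regular along its closed fibre, and therefore everywhere. In the same way, $X_\lambda\otimes\F_p$ is regular if $X\otimes\F_p$ is.

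Theorem \ref{th:VanFT} and continuity now give $(\Sigma^v\one)^i(X)\otimes\Z_{(\ell)}=0$ for $i>n$ and every prime $\ell\neq p$. The same holds for $\ell=p$ if $p$ is odd and $X\otimes\F_p$ is regular.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:Conn} and \ref{th:Open}]
Theorem \ref{th:Conn} is treated as the case $D=\emptyset$, one component of $X$ at a time. Let $f\colon\overline X\to S$ be the projection and $u\colon X\to\overline X$ the inclusion. As $\overline X$ and $S$ are regular, $f$ has a virtual tangent bundle $\mathcal T$. It has rank $n$ and restricts to the tangent bundle of $X/S$. Put $v=\mathcal T-n$. Then
\[\Sigma^\infty X_+\simeq f_*\Sigma^{\mathcal T}u_!\one_X\simeq\Sigma^{2n,n}f_*\Sigma^vu_!\one_X .\]
By localization, $u_!\one_X$ has a finite filtration whose graded pieces are the pushforwards of the spectra $\Sigma^{-|I|,0}\one_{D_I}$. By proper base change, $\underline\pi^{\PP^1}_{i+j,j}(X)(U)$ therefore has a finite filtration whose graded pieces are subquotients of the groups
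\[(\Sigma^v\one)^{\,n-|I|-i}(D_I\times_SU).\]

The scheme $U$ is excellent, and $U\to S$ is a regular morphism. So $D_I\times_SU$ is regular and projective over $U$, with closed fibre of dimension at most $n-|I|+e$. For $i<-e$, Theorem \ref{th:Van} applies to all these groups. This proves Theorem \ref{th:Open}.

If $D=\emptyset$, then $e\leq0$, which gives (1) and (2) of Theorem \ref{th:Conn}. If in addition $\calO_{S,s}/p$ is regular, then so is $(X\times_SU)\otimes\F_p$, which gives (3).
\end{proof}

\end{document}
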